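\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=25mm]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\di}{div}
\newcommand{\pa}{\partial}
\newcommand{\BR}{\mathbf R}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\ga}{\gamma}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ph}{\varphi}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\rr}{\bar r}
\newcommand{\CA}{\mathcal A}
\newcommand{\CN}{\mathcal N}
\newcommand{\CE}{\mathcal E}
\newcommand{\CP}{\mathcal P}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\newcommand{\bmm}{\mathbf m}

\begin{document}
\title[Pinch-off of an air cavity]{On the finite-time pinch-off of an air cavity for the free boundary Navier--Stokes system with surface tension}
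\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the three-dimensional free boundary Navier--Stokes system with surface tension and gravity has smooth unforced solutions in a bottomless ocean for which an air cavity pinches off at one point in finite time $T$ and leaves a bubble behind. The radius of the neck is asymptotic to $c_\sigma(T-t)/(2\mu)$, and its profile is asymptotically a parabola. The curvature and the velocity gradient blow up, although the velocity stays small in $H^1$, and the total energy can be arbitrarily small. The singularity is stable under axisymmetric perturbations without swirl. It also occurs for a bubble in an unbounded liquid and for a hole through a drop. The proof combines a Rayleigh--Plesset identity, a subcritical bound for the flow in the bulk, and a weighted energy estimate whose growth rate does not depend on the number of derivatives.
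\end{abstract}
\maketitle

\section{Introduction}
\subsection{Introduction}
We study a viscous incompressible liquid that occupies a moving domain $\Om_t\subset\BR^3$ with free surface $\Gamma_t$. Its velocity $u$ and pressure $p$ satisfy
\begin{equation}\label{NS}
\left\{\begin{aligned}
\rho(\pa_tu+(u\cdot\nabla)u)&=\operatorname{Div}\mathbf T(u,p),&\di u&=0&&\text{in }\Om_t,\\
\mathbf T(u,p)\mathbf n_t&=(c_\sigma\kappa_t-c_gx_3)\mathbf n_t,&\mathcal V_t&=u\cdot\mathbf n_t&&\text{on }\Gamma_t.
\end{aligned}\right.
\end{equation}
Here $\mathbf T(u,p)=2\mu Du-p\mathbf I$ and $Du$ is the symmetric gradient. The symbols $\mathbf n_t$, $\mathcal V_t$, $\kappa_t$ denote the outer normal, the normal velocity and the doubled mean curvature, which is negative for a ball. The constants $\rho,\mu,c_\sigma$ are positive and $c_g\ge0$.

Saito and Shibata \cite{SS24} proved that small perturbations of a flat ocean of infinite depth give global solutions of \eqref{NS}. Their theorem leaves open what happens farther from equilibrium. Experiments show that surface tension itself creates singularities: a neck of air in a viscous liquid collapses, and a bubble separates. We prove that this happens for \eqref{NS}.

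The mechanism is easy to see formally. Around a thin tube of air of radius $h$, the radial velocity is close to $hh_t/r$. Its normal stress on the tube is $-2\mu h_t/h$, and this has to balance $c_\sigma/h$. Hence $h_t\approx-c_\sigma/(2\mu)$. The difficulty is to justify this law up to the singular time. The neck has radius $T-t$ and length $\sqrt{T-t}$, and inertia enters the equations exactly at the second of these scales.

Let $r=(x_1^2+x_2^2)^{1/2}$. Throughout, an \emph{axisymmetric} vector field is understood to have no swirl.

\begin{defi}\label{def:pinched}
An axisymmetric domain $\Om_*$ is \emph{pinched} if the following hold.
\begin{enumerate}[(1)]
\item $\Om_*$ is smooth except at one point $(0,0,x_*)$. Near this point $\Om_*=\{r>h_*(z)\}$, where $z=x_3-x_*$, the function $h_*$ is smooth, and $h_*(0)=h_*'(0)=0<h_*''(0)$.
\item Outside a ball, $\Om_*$ coincides with $\{x_3<0\}$, with $\BR^3$, or with the empty set.
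\end{enumerate}
\end{defi}

The three cases include an ocean with an hourglass-shaped cavity, a liquid surrounding a dumbbell-shaped bubble, and a drop with a hole through it, each at the instant when the neck closes.

\subsection{Summary of main results}
Our results can be summarized as follows. Precise statements are in Subsection \ref{ss:main}.

\begin{theo}[finite-time pinch-off]\label{th:A}
Let $\Om_*$ be any pinched domain. There are smooth axisymmetric data $(\Om_0,u_0)$, with $\Om_0$ arbitrarily close to $\Om_*$, such that the solution of \eqref{NS} is smooth on a finite interval $[0,T)$ and its surface reaches the axis at exactly one point of the neck at time $T$. The same holds for all sufficiently close compatible axisymmetric data.
\end{theo}

\begin{theo}[behavior at the singular time]\label{th:B}
For these solutions the neck is a graph $r=h(z,t)$, and there are $z_T\in\BR$ and $k_T>0$ such that
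\[
\frac{h(z_T+\sqrt{T-t}\,\mathsf z,\,t)}{T-t}\longrightarrow\frac{c_\sigma}{2\mu}+k_T\mathsf z^2\qquad(t\to T),
\]
locally uniformly in $\mathsf z$. At the waist, $\kappa_t\sim2\mu/(c_\sigma(T-t))$ and $u_r/r\sim-1/(T-t)$. The quantity $\sup_{t<T}\|u(t)\|_{H^1(\Om_t)}$ is finite and can be made arbitrarily small.
\end{theo}

Since $\Om_*$ may be an ocean with a very small cavity, the total energy relative to the flat state can be arbitrarily small. So smallness of the energy and of $\|u_0\|_{H^1}$ does not imply global regularity. Also, $u\in L_\infty(0,T;L_6)$, so a Serrin condition on the velocity alone does not prevent blow-up of the curvature.

The theorems have limits. The initial surface is not a graph over the horizontal plane. The data are produced by a preparation described in Subsection \ref{ss:tr}. We do not treat perturbations that break the symmetry.

\subsection{Previous researches and our approach}
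Local wellposedness of \eqref{NS} is due to Solonnikov \cite{So91} for drops; Shibata \cite{Sh20} treats general domains. Global solutions near equilibrium were constructed by Beale \cite{Be84} in finite depth, and by Saito and Shibata \cite{SS24,SS26} in infinite depth.

Finite-time breakdown is known in the form of splash singularities. These were found by Castro, C\'ordoba, Fefferman, Gancedo and G\'omez-Serrano \cite{CCFGG} and by Coutand and Shkoller \cite{CS} without surface tension, and by Giga and Gu \cite{GG} with surface tension. In a splash, two regular sheets of the surface touch, and the curvature stays bounded.

Singularities with unbounded curvature have recently been constructed for other equations. Luo and Yang \cite{LY} constructed Euler flows in which a tubular cavity collapses onto a circle. Wheeler \cite{Wh} proved pinch-off for surface diffusion.

The linear collapse law and the parabolic profile were discovered through experiments, computation and formal analysis by Doshi et al.\ \cite{Do}; see also \cite{SDB} and the book \cite{EF}. We know of no proof in the literature that a cavity pinches off under \eqref{NS}.

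Our proof has three parts. Put $\tau=T-t$.
\begin{enumerate}[(1)]
\item We estimate $K$ derivatives in time and along the surface, weighted by $\tau$ and by $(\tau+z^2)^{1/2}$ respectively. Their norm grows at most like $\tau^{-a}$, \emph{with $a$ independent of $K$}. For large $K$, interpolation then turns integral bounds into pointwise bounds for low derivatives, with an arbitrarily small loss.
\item An $H^1$ estimate shows that the bulk flow is subcritical for the Navier--Stokes scaling.
\item Integrating the momentum equation away from the wall gives an identity of Rayleigh--Plesset type. By (1) and (2), its error terms gain a power of $\tau$, and this closes the argument.
\end{enumerate}
We use Alinhac's good unknown \cite{Al}, as Masmoudi and Rousset \cite{MR} did for viscous surface waves. Coupling a high norm to a better low norm by interpolation is familiar from Guo and Tice \cite{GT}. The use of very many derivatives near a singularity is inspired by \cite{MRRS}.

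\section{Notation and main results}
\subsection{Notation and coordinates}\label{ss:co}
After rescaling length and time we may assume $\rho=\mu=1$ and $c_\sigma=2$. Let $M$ be the smooth surface obtained from $\pa\Om_*$ by replacing the singular point by a circle.

Choose an axisymmetric transversal unit field on $M$ that points into the liquid, equals $e_r$ near the neck, and equals $-e_3$ on the flat end if there is one. On its lines choose a coordinate $\sigma$ such that Lebesgue measure is $d\sigma\,dy$, where $dy$ is a fixed smooth area element on $M$. We arrange that
\[
\sigma=r^2/2,\quad y=(z,\theta)\quad\text{near the neck},\qquad \sigma=-x_3,\quad y=(x_1,x_2)\quad\text{on the flat end}.
\]
A surface close to $\pa\Om_*=\{\sigma=A_*\}$ is a graph $\sigma=A(y)$, with the liquid in $\sigma>A$. Near the neck $A=h^2/2$.

Fix $s_0>0$ such that the coordinates are valid up to $\sigma=A_*+6s_0$. Then fix $y_0\ll s_0$ such that the neck coordinates are valid on $|z|\le3y_0$, and such that $A_*\le s_0/100$ and $\frac12\le h_*''/h_*''(0)\le2$ there. Put $\CN=\{|z|\le y_0\}$. Let $A_\flat$ be $A_*$ times an axisymmetric cut-off that vanishes on $\CN$ and equals $1$ outside $\{|z|<2y_0\}$.

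Let $\chi_0(s)$ equal $1$ for $s\le s_0$ and $0$ for $s\ge2s_0$, with $|\chi_0'|\le2/s_0$. We fix the domain by the Hanzawa-type transformation
\[
\sigma=s+\CA,\qquad \CA=A_\flat+\chi_0(s)(A-A_\flat),\qquad J=1+\CA_s .
\]
It is independent of time for $s\ge2s_0$, and it is extended by the identity to the rest of the liquid. In these coordinates $\nabla$ and $\di$ act on $y$ only, except in the physical quantities $\nabla u$ and $u\cdot\nabla u$.

We write $|\cdot|_2$ and $|\cdot|_\infty$ for the $L_2$ and $L_\infty$ norms in $s\in(0,3s_0)$. We write $\|\cdot\|$ for the $L_2$ norm over the fixed domain or over $M$, and $\|\cdot\|_I$ for its $L_2$ norm over a time interval $I$.

\subsection{Transformed problem}\label{ss:tr}
Let $U$ and $Z$ be the $y$- and $\sigma$-components of a divergence free field. Its \emph{flux} is $w=(V,W)$, where
\[
V=JU,\qquad W=Z-\nabla\CA\cdot U,\qquad\text{so that}\quad\di V+W_s=0 .
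\]
Conversely, every divergence free $w$ on the fixed domain defines a divergence free field $u[w]$ on $\Om_t$. From now on $w$ is the flux of the solution, and $\ph=(V_\ph,W_\ph)$ is the flux of a test field.

For small $\ep>0$, let $\Om^\ep$ be obtained from $\Om_*$ by adding to $h_*$ a fixed cut-off multiplied by $\ep$; the cut-off is $1$ on $\CN$. We produce initial data as follows. The liquid is first held at rest in $\Om^\ep$ by an external pressure, which is then released.

Let $b(t)=b_0(t/\ep)$, where $b_0$ is smooth, nonincreasing, equal to $1$ on $(-\infty,0]$ and equal to $0$ on $[1/4,\infty)$. Let $\Pi_0(y)$ be the value of $\kappa-c_gx_3/2$ on $\pa\Om^\ep$. It has compact support. Put $\Pi=\Pi_0\,(h_*+\ep)/r$ over $\CN$ and $\Pi=\Pi_0$ outside $\{|z|<2y_0\}$, joined by a cut-off in $z$. On the surface set
\[
S=\kappa_t-c_gx_3/2-b\Pi .
\]
The \emph{prepared problem} is \eqref{NS} with the stress condition $\mathbf T\mathbf n_t=2S\mathbf n_t$, and with $u=0$, $\Om_t=\Om^\ep$ for $t\le0$. For $t\ge\ep/4$ it coincides with \eqref{NS}. Its weak form is
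\begin{equation}\label{weak}
\int_{\Om_t}\big\{(\pa_tu+u\cdot\nabla u)\cdot u[\ph]+2Du:Du[\ph]\big\}dx+2\int_MSW_\ph|_{s=0}\,dy=0,\qquad A_t=W|_{s=0}.
\end{equation}
On $\CN$ we have
\begin{equation}\label{curv}
\kappa_t=\frac1{h(1+h_z^2)^{1/2}}-\frac{h_{zz}}{(1+h_z^2)^{3/2}},\qquad h\Pi=(h_*+\ep)\Pi_0=1+O(\ep+z^2).
\end{equation}

\subsection{Definition of solutions}
By a \emph{smooth solution} we mean a pair $(u,A)$ that satisfies \eqref{weak} for all divergence free $H^1$ test fields, and whose time derivatives of all orders are continuous with values in every $H^k$. Data are \emph{compatible} if $u_0$ is divergence free and has no tangential stress. We use the following standard form of the local theory; its sources are given in the appendix.

\begin{prop}\label{pr:loc}
Smooth compatible data generate a unique local solution, which is smooth after the initial time. On compact subintervals of its open interval of existence, it depends continuously in all the above norms on $(u_0,A_0)\in H^3\times H^5$. It can be continued as long as $\|u\|_{H^3}+\|A\|_{H^5}$ is bounded, $A$ stays close to $A_*$, and $\min h$ stays away from $0$.
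\end{prop}

By uniqueness, the solution of the prepared problem is axisymmetric.

\subsection{Main results}\label{ss:main}
Put $M'=M\setminus\{|z|<y_0/2\}$.

\begin{theo}\label{th:main}
Let $\Om_*$ be pinched. For all sufficiently small $\ep$, the prepared problem has a smooth solution on $(-\infty,T)$, where $\ep/2<T<2\ep$, with the following properties.
\begin{enumerate}[$(1)$]
\item As $\ep\to0$,
\[
\sup_{t<T}\big(\|u\|_{H^1(\Om_t)}+\|h-h_*\|_{C^2(\CN)}+\|A-A_*\|_{H^4(M')}\big)\to0 .
\]
\item As $t\to T$, $A$ converges in $H^4(M')$ and $h$ converges in $C^2(\CN)$. The limit $h_T\ge0$ vanishes at exactly one point $z_T$, and $h_T''(z_T)>0$.
\item For $\ep/4\le t<T$ and $|z|\le y_0$,
\begin{equation}\label{asym}
|h(z,t)-h_T(z)-(T-t)|\le C(T-t)^{1/5}\big(T-t+(z-z_T)^2\big).
\end{equation}
At the minimum point of $h(\cdot,t)$, we have $(T-t)\kappa_t\to1$ and $(T-t)u_r/r\to-1$.
\end{enumerate}
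\end{theo}

\begin{theo}\label{th:stab}
Fix such an $\ep$. Prescribe at time $\ep/4$ smooth compatible axisymmetric data that are sufficiently close in $H^3\times H^5$ to the solution of Theorem \ref{th:main}. Then the solution of \eqref{NS} is smooth up to a finite time $T'$ and bounded in $H^1$. It satisfies $(2)$, and it satisfies $(3)$ for $t$ near $T'$, with $T'$ in place of $T$.
\end{theo}

These two theorems imply Theorems \ref{th:A} and \ref{th:B}, with $\ep/4$ as the initial time.

Section \ref{s:3} sets up a bootstrap argument on dyadic time steps. Section \ref{s:4} proves the collapse law and the $H^1$ bound. Section \ref{s:5} proves the estimate of order $K$, and Section \ref{s:6} closes the argument.

\section{Scales and bootstrap assumptions}\label{s:3}
\subsection{Scales}
Let $m(t)=\min_\CN h(\cdot,t)$, attained at $z(t)$. Put $t_0=0$ and
\[
\tau_n=m(t_n),\qquad z_n=z(t_n),\qquad t_{n+1}=t_n+\tau_n/2 .
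\]
Put also $t_{-1}=-\ep/2$, $\tau_{-1}=\ep$ and $z_{-1}=0$. We work in the step $[t_n,t_{n+1}]$ and write $\tau=\tau_n$.

Let $\ell=\tau+(z-z_n)^2$ on $\CN$ and $\ell=1$ outside $\{|z|<2y_0\}$, joined by a fixed cut-off. Define
\[
d=\ell^{1/2},\qquad\om=d/\tau^{1/2},\qquad\rr=(2s+\ell^2)^{1/2},\qquad L=1+|\log\ell| .
\]
These weights do not depend on time within a step. We have $1\lesssim\om\lesssim\tau^{-1/2}$, and $\ell,d,\rr$ are comparable to $1$ outside $\CN$. The surface is described by
\[
\ga=(\ga_1,\ga_2)=(A/\ell^2,\ \nabla A/\ell),\qquad q=A_t/\ell .
\]

Cover $M$ by the neck chart $|z|<3y_0$ and by finitely many charts that are disjoint from $\CN$ and in which $dy$ is Lebesgue measure. One of them contains the flat end. In the neck chart all fields are axisymmetric, so $y$ reduces to $z$ and $V$ is a scalar. Choose cut-offs $\lambda$ in these charts such that the interiors of the sets $\{\lambda=1\}$ cover $M$. Let $\chi(s)$ equal $1$ for $s\le3s_0$ and $0$ for $s\ge4s_0$. Set
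\[
Y_0=\tau\pa_t,\qquad Y_1=\lambda\chi d\,\pa_{y_k},\qquad Y^\al=Y_0^iY_1^j\quad(i+j=K).
\]
The index $\al$ records $i$, the chart and $k$. The operator $Y_0^K$ acts on the whole domain. If $j\ge1$, we write $Y^{\al'}=Y_0^{i+1}Y_1^{j-1}$.

For other indices, $Y^\be$ is any product of $|\be|$ factors $\tau\pa_t$ and $\chi d\,\pa_{y_k}$. The symbol $Y^{\le k}F$ denotes a linear combination of the $Y^\be F$ with $|\be|\le k$, whose coefficients are bounded together with their $Y$-derivatives.

The parameters $a\ge2$, $K$, $\mathsf M\ge1$ and $\ep$ will be chosen in this order. We distinguish three kinds of bounds.
\begin{itemize}
\item $C_0$ denotes constants that depend only on $\Om_*$, $c_g$ and the fixed cut-offs. \emph{They do not depend on $a$, $K$ or $\mathsf M$.}
\item $F\lesssim G$ means $F\le CG$ with $C$ independent of $\ep$ and $n$.
\item $F\prec G$ means $F\lesssim\tau^{-\eta}G$, where $\eta\to0$ as $K\to\infty$ for fixed $a$. Only finitely many such bounds are used, and we take $K$ so large that $\eta<1/100$ in all of them.
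\end{itemize}
Finally, $\nu>0$ is a small exponent that may depend on $K$ and may decrease from line to line.

\subsection{Bootstrap assumptions}
For a flux $\ph=(V,W)$, with $U=V/J$ and $Z=W+\nabla\CA\cdot U$, define
\begin{align*}
v^0[\ph]&=(V,\ W/\rr),&\xi^0[\ph]&=(\rr V_s,\ \nabla V,\ \nabla W/\rr,\ W/\rr^2,\ V),\\
v[\ph]&=(V,\ Z/\rr),&\xi[\ph]&=\xi^0[\ph]+\bb U,\qquad\bb=(0,\ 0,\ \nabla^2\CA/\rr,\ \nabla\CA/\rr^2,\ 0).
\end{align*}
Beyond $s=4s_0$ we let $v[\ph]=u[\ph]$ and $\xi[\ph]=(\nabla u[\ph],u[\ph])$. We abbreviate $v=v[w]$ and $\xi=\xi[w]$, and put
\[
X_\al^2=\|Y^\al v\|^2+\tau\|\om^2Y^\al\ga_1\|^2+\tau\|\om Y^\al\ga_2\|^2,\qquad X^2=\sum_\al\mathsf M^iX_\al^2,\qquad\La=\tau^{-a}.
\]
Fix a small $\delta=\delta(\Om_*)>0$. We assume that, for $t_n\le t\le t'$, where $t'\le t_{n+1}$,
\begin{gather}
\|h_{zz}-h_*''\|_{L_\infty(\CN)}\le\delta,\quad\|A-A_*\|_{H^4(M')}\le\delta,\quad\frac\tau4\le m(t)\le2\tau,\quad|z(t)-z_n|\le\tau^{1/2},\label{B1}\\
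\|u(t)\|_{H^1}^2+\int_{t_n}^t\|v_t\|^2\le|\log\ep|,\label{B2}\\
X(t)^2+\int_{t_n}^t\sum_\al\|Y^\al\xi\|^2\le\La^2 .\label{B3}
\end{gather}
We also assume that these bounds held in all earlier steps, and that $0.4\le\tau_{k+1}/\tau_k\le0.8$ for $0\le k<n$. They hold trivially in the step $[t_{-1},t_0]$.

Put $I=[t_{n-1},t']$. Its length is comparable to $\tau$, and the weights of two consecutive steps are comparable. By \eqref{B1}, on $\CN$ we have $h\approx\ell$, $|h_z|\le C_0d$ and $|h_{zz}|\le C_0$. Hence $|\ga|+|d\nabla\ga|\le C_0$ everywhere.

\subsection{Preliminaries}
The letter $c$ denotes any matrix function of $(s,y,\ga)$ with the following properties. All its derivatives with respect to $\rr^2\pa_s$, $d\nabla$ and $\pa_\ga$ are bounded. Those that contain $\pa_\ga$ are $O(\ell/\rr)$ and vanish for $s\ge2s_0$. On $s=0$ we also allow $c$ to depend smoothly on $b$. With this notation,
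\begin{equation}\label{bform}
\bb=(d/\rr)\,(c\,d\nabla\ga+c),\qquad\ga_2=d\,Y^{\le1}\ga_1,\qquad\pa_t\ga_1=q/\ell,\qquad\pa_t\ga_2=d^{-1}Y^{\le1}q .
\end{equation}

\begin{lemm}\label{le:str}
The following hold, with constants of type $C_0$.
\begin{enumerate}[$(1)$]
\item $u[\ph]=c\,v[\ph]$, $\nabla u[\ph]=c\,\xi[\ph]$ and $Z_s=c\,\xi[\ph]$. Moreover $|u[\ph]|\approx|v[\ph]|$ and $|\nabla u[\ph]|+|u[\ph]|\approx|\xi[\ph]|$.
\item The equation \eqref{weak} reads
\begin{equation}\label{weak2}
\int(\bmm v_t+f)\cdot v[\ph]+\int\bc\,\xi\cdot\xi[\ph]+2\int_MSW_\ph=0,
\end{equation}
where
\[
f=(\ell/\rr)\,q\,c\,\xi+c\,v\otimes\xi,\qquad S=\ell^{-1}c-\ba:\nabla^2A .
\]
The matrices $\bmm$, $\bc$, $\ell\ba$ are symmetric and of type $c$. The matrices $\bmm$, $\ell\ba$ and the first diagonal block $\bc_{11}$ are uniformly positive definite. The matrix $\bmm$ does not depend on $\ga_2$.
\item $|v[\ph]|_\infty\le C_0L^{1/2}|\xi[\ph]|_2$, and
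\[
|(d/\rr)V_\ph|_2+|\xi^0[\ph]|_2+|W_\ph(0)|/\ell\le C_0|\xi[\ph]|_2 .
\]
\item $\|\xi[\ph]\|\le C_0(\|Du[\ph]\|+\|v[\ph]\|)$.
\end{enumerate}
\end{lemm}

\begin{proof}
Over $\CN$ we have $r^2=2s+2\chi_0\ell^2\ga_1\approx\rr^2$ and
\[
u_z=U,\quad u_r=Z/r,\quad\pa_r=\frac rJ\pa_s,\quad\pa_z=\pa_y-\frac{\CA_y}J\pa_s,\quad Z_s=-J\pa_zu_z .
\]
So $\pa_ru_z$, $\pa_zu_z$, $\pa_zu_r$, $u_r/r$ and $u_z$ are obtained from $\xi$ by an invertible triangular matrix of type $c$. This gives (1) over $\CN$. Elsewhere all weights are comparable to $1$, and (1) is the chain rule together with $W_s=-\di V$.

The Eulerian time derivative is $\pa_t-\CA_t\pa_\sigma$. For $s\le s_0$ over $\CN$, the only time-dependent coefficient in $u=cv$ is the factor $\rr/r$ in front of $v_2=\rr\xi_4$. In the remaining region $\rr\approx1$. This gives the form of $f$. The form of $S$ follows from \eqref{curv}. If only $\xi_1$ is nonzero, then $\nabla u$ has rank one, so $2|Du|^2\ge|\nabla u|^2$. Hence $\bc_{11}$ is positive definite.

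For (3), note that $|1/\rr|_2^2\le C_0L$. Therefore $|V|_\infty\le C_0L^{1/2}(|\rr V_s|_2+|V|_2)$. Integration of $\pa_s(Z^2/\rr^2)$ gives $|Z/\rr|_\infty\le C_0(|Z/\rr^2|_2+|Z_s|_2)$, and the same holds for $W$. Now use $dL\le C_0$ and \eqref{bform}.

For (4), consider a sector $\{|z|<y_0,\ h<r<s_0^{1/2},\ |\theta-\theta_0|<\pi/4\}$. Since $|h_z|\le C_0y_0$ and $y_0$ is small, it is star-shaped with respect to a fixed ball. Korn's constant of such a domain depends only on its diameter and on the ball \cite{KO}. Finitely many sectors cover the neck, and the rest of $\Om_t$ is uniformly Lipschitz.
\end{proof}

A \emph{box} is a set $I\times B$, where $B$ is an outer chart or an interval of length comparable to $d$ in the neck chart. A family of $O(|\log\tau|)$ boxes covers $I\times M$. On a box, $\om$ and $d$ are essentially constant, and we define Sobolev norms by means of the $Y^\be$.

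\begin{lemm}\label{le:int}
\begin{enumerate}[$(1)$]
\item For $|\be|\le K$,
\begin{equation}\label{top}
\|Y^\be\xi\|_I+\tau^{-1/2}\|Y^\be v\|_I+\|\om^2Y^\be\ga_1\|_I+\|\om Y^\be\ga_2\|_I\lesssim\La .
\end{equation}
If $|\be|\le K-1$, the right side can be replaced by $\tau^\nu\La$, and $\|\om^2d^{-1}Y^\be\ga_2\|_I\lesssim\La$.
\item For each fixed $\be$, pointwise on $I\times M$,
\begin{equation}\label{low}
\begin{gathered}
|Y^\be\ga_1|+d^{-1}|Y^\be\ga_2|\prec1,\qquad|Y^\be v_t|_2\prec(d\tau)^{-1/2},\\
|Y^\be\xi|_2+|Y^\be v|_\infty+|Y^\be q|\prec d^{-1/2}.
\end{gathered}
\end{equation}
Moreover $\|Y^\be\xi\|+\|Y^\be q\|+\tau^{1/2}\|v_t\|\prec1$ at every time of $I$.
\item Let $F_i$ be functions on a box with values in Banach spaces, and let $N=\sum|\be_i|$. Then
\begin{equation}\label{prod}
\Big\|\prod_i|Y^{\be_i}F_i|\Big\|_{L_2}\lesssim\sum_i\|F_i\|_{H^{\max(|\be_i|,\,N-2)}}\prod_{j\ne i}\|F_j\|_{W^{2}_\infty}.
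\end{equation}
\end{enumerate}
\end{lemm}

\begin{proof}
On rectangles, the $L_2$ norms of a function and of its pure derivatives of order $K$ control its $H^K$ norm. We apply this for each $s$, on rectangles with sides $\tau$ and $\chi(s)d$. Then \eqref{B3} gives \eqref{top}. For $\be=0$, the left side of \eqref{top} is $O(\tau^{-1})$ by \eqref{B1} and \eqref{B2}. Since $a\ge2$, interpolation gains a factor $\tau^{1/K}$ for $|\be|\le K-1$. The last bound in (1) follows from \eqref{bform}.

By \eqref{B2}, $\|\xi\|_I\prec\tau^{1/2}$ and $\|v_t\|_I\prec1$. Interpolate these bounds, and $|\ga|\le C_0$, with \eqref{top}, and apply the Sobolev inequality in $(t,y)$. A box in the neck has measure comparable to $\tau d$, and on the flat end we use unit squares. The loss is $\tau^{-C(a+1)(|\be|+2)/K}$. This proves (2) for $\ga$, $\xi$ and $v_t$. The bounds for $v$ and $q=W(0)/\ell$ follow as in Lemma \ref{le:str} (3).

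For (3), move $\min(|\be_i|,2)$ derivatives into each $F_i$. Then apply the usual Gagliardo--Nirenberg--Moser product inequality, which holds for functions with values in a Banach space.
\end{proof}

\section{Estimates of low order}\label{s:4}
This section proves two theorems under the assumptions of Section \ref{s:3}. Put
\[
\Theta=\ell^2\big(\rr|V_{ss}|+|\nabla V_s|+|\nabla^2V|/\rr\big).
\]

\begin{theo}\label{th:RP}
For each fixed $\be$ and small $\ep$, we have on $I$
\begin{gather}
|Y^\be(h_t+1-b)|\prec\om d^{1/2}\quad\text{on }\CN,\label{RP}\\
|Y^\be\ga_1|+d^{-1}|Y^\be\ga_2|\lesssim1,\label{geo}\\
|Y^\be q|+|(\ell/\rr)Y^\be\xi|_2\lesssim\om,\qquad|Y^\be q|+|(\ell/\rr)Y^\be\xi|_2\prec\om^{1/2},\label{near}\\
|q|+|(\ell/\rr)\xi|_2\le C_0\om,\qquad|\Theta|_2\le C_0\om^2 .\label{sharp}
\end{gather}
Furthermore,
\begin{equation}\label{drift}
\begin{gathered}
\|h_{zz}-h_*''\|_{L_\infty(\CN)}+\|A-A_*\|_{H^4(M')}\lesssim\ep^{1/5},\\
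m'=-(1-b)+O(\tau^{1/5}),\qquad z'(t)=O(\tau^{-3/10}).
\end{gathered}
\end{equation}
\end{theo}

\begin{theo}\label{th:H1}
The quantity $\sup_{t\le t'}\|u\|_{H^1}^2+\int_0^{t'}\|v_t\|^2$ is bounded by a number that does not depend on $n$ and tends to $0$ with $\ep$.
\end{theo}

\subsection{Proof of Theorem \ref{th:RP}}
Every $\prec$ estimate in this proof also holds after applying a fixed $Y^\be$, because \eqref{low} does. We omit $Y^\be$ from the notation. Put $f_*=(d\tau)^{-1/2}$, so that $\ell f_*=\om d^{1/2}$ and $d^{-3/2}\lesssim f_*$.

\textbf{Step 1: An equation along the fibers.} Rewrite \eqref{weak2} as
\[
\int\big(G\cdot\xi^0[\ph]+F\cdot v^0[\ph]\big)+2\int_MSW_\ph=0 .
\]
The components $G_1,\dots,G_4$ are those of $\bc\xi$. By \eqref{bform} and \eqref{low},
\[
|G_k|_2\prec d^{-1/2}\quad(k\le4),\qquad|G_5|_2+|F|_2\prec f_* .
\]
Take $\ph=(\phi_s,-\di\phi)$, where $\phi$ is an arbitrary tangential field supported in $s<3s_0$. With $\CP=\pa_s(\rr G_1)+\di G_2-G_5-F_1$, integration by parts gives
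\begin{equation}\label{ode}
\CP_s=-\nabla\Big(\frac{G_4}{\rr^2}+\frac{F_2}\rr-\di\frac{G_3}\rr\Big),\qquad G_1|_{s=0}=0,\qquad\CP|_{s=0}=-2\nabla S .
\end{equation}
Let $\psi(s)$ equal $1$ near $0$ and vanish for $s\ge s_0$. The average $\langle\CP\rangle=-\int\psi'\CP\,ds$ is $\prec f_*$, by one integration by parts in $s$. We integrate \eqref{ode} from the support of $\psi'$ and use $\int_s^{3s_0}\rr^{-4}\lesssim\rr(s)^{-2}$. This gives
\begin{equation}\label{P}
|\CP|\prec f_*(1/\rr+1/d).
\end{equation}

\textbf{Step 2: The collapse law.} Work over $\CN$ with $s\le s_0$. Put $D_\theta=u_r/r$ and $D_z=\pa_zu_z$, so that $\pa_ru_r=-D_\theta-D_z$. In $2Du:Du[\ph]$, the undifferentiated $W_\ph$ appears only in the term $(4D_\theta+2D_z)Z_\ph/r^2$. Incompressibility gives $r^2\pa_sD_\theta=-2D_\theta-D_z$. Hence
\[
G_4/\rr^2=-2\pa_sD_\theta .
\]
Insert this and \eqref{ode} into the identity $\CP(0)=\langle\CP\rangle-\int\psi\CP_s\,ds$. The result is
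\[
\pa_z\big(S+D_\theta|_{s=0}+E_1\big)=E_2,\qquad|E_1|+|E_2|\prec f_* .
\]
At $z=y_0$ the expression in parentheses is $\prec\tau^{-1/2}$. Also $\int f_*\,dz\lesssim\tau^{-1/2}\lesssim f_*$. Therefore
\[
|S+D_\theta|_{s=0}|\prec f_* .
\]
Now multiply by $h$. By \eqref{curv} and \eqref{low}, $|hS-(1-b)|\prec\ell$; here we use that $b=0$ on $I$ unless $\tau\approx\ep$. Moreover $hD_\theta|_{s=0}=h_t+h_zU$ and $|h_zU|\prec d^{1/2}$. This proves \eqref{RP}.

\textbf{Step 3: The shape of the surface.} Let $d_k$ be the weight of step $k\le n$. By \eqref{B1} and the geometric decay of $\tau_k$, we have $|z_n-z_k|\lesssim\tau_k^{1/2}$, so $d\lesssim d_k$. For fixed $j\ge2$, \eqref{RP} gives on $\CN$
\begin{equation}\label{sum}
d^{\,j-2}\int_0^{t'}|\pa_z^jh_t|\,dt\lesssim\sum_{k\le n}\tau_k^{1/2-\eta}d_k^{-1/2}\lesssim\ep^{1/5}.
\end{equation}
By Lemma \ref{le:int}, $\|A_t\|_{H^j(M')}\prec1$, and the integral of this norm is $O(\ep^{1-\eta})$. These bounds prove the first line of \eqref{drift}, and they prove \eqref{geo} for derivatives in $y$. The second line of \eqref{drift} follows from $m'=h_t$ and $z'=-h_{zt}/h_{zz}$ at $z(t)$, where $d\approx\tau^{1/2}$.

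Put $\vartheta=\min(\om d^{1/2},d^{-1/2})$. Taking geometric means of the two entries, we find
\begin{equation}\label{theta}
\vartheta\le\om^{1/2},\qquad\vartheta\le\tau^{1/8}\om,\qquad\text{and also}\quad\om d^{1/2}\lesssim\tau^{1/4}\om^2 .
\end{equation}
By \eqref{RP} and \eqref{low}, $|Y^\be h_t|\lesssim1+\tau^{-\eta}\vartheta\lesssim\om$. Since $\tau\om/\ell\lesssim1$, the time derivatives in \eqref{geo} are bounded on $\CN$. Outside $\CN$ they are $\prec\tau$. It follows that everywhere
\begin{equation}\label{qb}
|Y^\be q|\le C_\be+C\tau^{-\eta}\vartheta,
\end{equation}
where $C_\be$ is of type $C_0$ when $\be=0$.

\textbf{Step 4: The velocity near the wall.} We have $|\nabla V|_\infty\prec d^{-3/2}$, $|V|_\infty\prec d^{-1/2}$ and $\xi_3=(\nabla(\rr^2\xi_4)-\nabla\CA\,\nabla U)/\rr$. Hence
\[
|(\ell/\rr)\xi_k|_2\prec d^{1/2}\qquad(k=2,3,5).
\]
From $W=\ell q-\int_0^s\di V$ and $|\nabla\CA|\lesssim\ell d$ we get
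\[
|(\ell/\rr)(\xi_4-\ell q/\rr^2)|_2\prec d^{1/2},\qquad\text{while}\quad|\ell^2/\rr^3|_2\le C_0 .
\]

For the shear $\xi_1$, note that $|\pa_s(\rr G_1)-\CP|_2\prec f_*$. With \eqref{P} and $G_1(0)=0$ this gives $|G_1|\prec f_*(1+\rr/d)$. We use this bound where $\rr\le d$, and we use $|G_1|_2\prec d^{-1/2}$ where $\rr\ge d$. We obtain
\[
|(\ell/\rr)G_1|_2+|\ell^2\pa_sG_1|_2\prec\ell f_*=\om d^{1/2}.
\]
Now solve $G_1=\sum_k\bc_{1k}\xi_k$ for $\xi_1$, and use \eqref{geo}. We also have the trivial bound $|(\ell/\rr)Y^\be\xi|_2\prec d^{-1/2}$. Together these show that $|(\ell/\rr)Y^\be\xi|_2$ satisfies \eqref{qb}. By \eqref{theta}, this proves \eqref{near} and the first part of \eqref{sharp}.

The last two terms of $\Theta$ are $\prec d^{1/2}$ in $|\cdot|_2$. Using $W_s=-\di V$, the same holds for $\ell^2\pa_s\xi_k$, $k\ge2$, up to terms bounded by $C_0(\ell/\rr)|\xi|$. Differentiate $G_1=\sum\bc_{1k}\xi_k$ in $s$ and use $\rr V_{ss}=\pa_s\xi_1-\xi_1/\rr^2$. This gives
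\[
|\Theta|_2\le C_0|(\ell/\rr)\xi|_2+C\tau^{-\eta}\om d^{1/2}\le C_0\om^2 .\qquad\qed
\]

\subsection{Proof of Theorem \ref{th:H1}}
Take $\ph=w_t$ in \eqref{weak2}, so that $W_\ph=A_{tt}$ on $s=0$. By \eqref{near},
\[
|\xi[w_t]-\xi_t|\prec\om^{1/2}(1/\rr+d/\rr^2)|V|,\qquad|\bc_t|\prec\om^{1/2}/\rr,\qquad|v[w_t]-v_t|_2\prec1 .
\]
Hence the viscous term is $\frac d{dt}\|Du\|^2$ plus an error. By \eqref{low} and \eqref{near}, the contribution of the neck to this error is
\[
\prec\int\om\,d^{-5/2}\,dz\lesssim\tau^{-3/4}.
\]
The outer charts contribute $\prec1$.

For $s\le3s_0$ we have $|f|_2\prec1/d$, so $\|f\|^2\prec\tau^{-1/2}$ in that region. In the remaining region the convection term is bounded by
\[
C\|u\|_{H^1}^2\|v_t\|^{1/2}\|\xi_t\|^{1/2}\prec\tau^{-3/4}.
\]
The surface term equals $2\frac d{dt}\int SA_t-2\int S_tA_t$. On the neck, $|(S_t+b'\Pi)A_t|\prec\om/\ell$, and the integral of this is $\prec\tau^{-1/2}$. The outer charts again contribute $\prec1$. Altogether,
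\begin{equation}\label{H1}
\frac d{dt}\Big(\|Du\|^2+2\int_MSA_t\Big)+C_0^{-1}\|v_t\|^2\le C\tau^{-4/5}+2|b'|\,\Big|\int_M\Pi A_t\Big| .
\end{equation}
The expression in parentheses does not depend on the step, and it vanishes at $t=0$. We have $\sum\tau_k^{1/5}\lesssim\ep^{1/5}$ and $\int|b'|=1$. The functions $\ell S$ and $\ell\Pi$ are bounded in $L_2\cap L_\infty$ by \eqref{B1}. So both surface integrals are $O(\|u\|_{H^1})$, by Lemma \ref{le:str} (3).

In the fixed coordinates, $\|\pa_tu\|\lesssim\|v_t\|+\tau^{-1/4-\eta}$. Hence
\[
\|u(t)\|^2\lesssim\ep\Big(1+\int_0^t\|v_t\|^2\Big).
\]
Integration of \eqref{H1} and Korn's inequality now give a bound independent of $\ep$ and $n$. In particular $\|u\|\lesssim\ep^{1/2}$.

Finally, split the surface integrals at $|z|=\delta'$, and use the ordinary trace inequality on the outer part. They are then $O(\delta'^{1/2})+C_{\delta'}\ep^{1/4}$. Since $\delta'$ is arbitrary, the bound tends to $0$ with $\ep$. \qed

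\section{Weighted estimates of high order}\label{s:5}
Write $X_n$ for the quantity $X$ of step $n$. This section proves the following theorem.

\begin{theo}\label{th:top}
If $\mathsf M$ is large in terms of $K$, then for $t_n\le t\le t'$
\begin{equation}\label{step}
X_n(t)^2+\int_{t_n}^t\sum_\al\|Y^\al\xi\|^2\le C_0X_n(t_n)^2+C\tau^\nu\La^2 .
\end{equation}
For $n\ge1$, moreover,
\begin{equation}\label{junc}
X_n(t_n)^2\le C_0X_{n-1}(t_n)^2+C\tau^\nu\La^2 .
\end{equation}
\end{theo}

\subsection{Preliminaries}
All products are estimated box by box with \eqref{prod}. The resulting factor $|\log\tau|$ is absorbed by the powers of $\tau$ that we gain. The table below lists the norms that enter \eqref{prod}. Factors depending on $s$ are measured in $|\cdot|_2$, unless $|\cdot|_\infty$ is indicated.
\[
\begin{array}{c|c|c}
\text{factor}&W^2_\infty&H^K\\\hline
\ga&\lesssim1&\lesssim\La/\om\\
(\ell/\rr)\xi&\lesssim\om\ \text{ and }\prec\om^{1/2}&\lesssim\La\\
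(d/\rr)V,\ \ dL\xi&\prec d^{1/2}&\lesssim\La\\
\xi,\ \ v/\rr,\ \ v\text{ in }|\cdot|_\infty&\prec d^{-1/2}&\prec\La\\
q&\prec\om^{1/2}&\prec\tau^{-1/4}\om^{-1/2}\La\\
(\ell/\rr)v_t&\prec\tau^{-3/8}\om&\lesssim\tau^{\nu-1/2}\La\ \text{ (in $H^{K-2}$)}
\end{array}
\]
In the first three rows, the $H^{K-1}$ norm is smaller by a factor $\tau^\nu$. Also $\|q\|_{H^{K-1}}\lesssim\tau^\nu\La$.

The first four rows follow from Lemmas \ref{le:str} and \ref{le:int} and Theorem \ref{th:RP}. Here $\|c\xi\|_{H^K}\lesssim\La$ by the first two rows, and this controls $Z_s$.

For $q$, write $q=Z(0)/\ell-\ga_2\cdot U(0)$. All terms are $O(\La)$ at order $K$ and $O(\tau^\nu\La)$ at order $K-1$, except possibly the one in which $\ga_2$ carries the high norm. That term is $\prec\om^{-1}d^{-1/2}\La$ at order $K$, and $\prec\om^{-2}d^{1/2}\La\lesssim\tau^{1/4}\La$ at order $K-1$. This gives the stated bounds.

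In the last row, $|(\ell/\rr)Y^\be v_t|_2$ is $\prec(d\tau)^{-1/2}$ and also $\prec d^{3/2}\tau^{-1}$. We take the geometric mean with weights $\frac14$ and $\frac34$.

We now describe the remainders. Each product below may have a bounded coefficient and any number of factors $Y^\be\ga$. Its \emph{order} is the total number of derivatives.

A \emph{viscous remainder} is a sum of terms of the following kinds.
\begin{enumerate}
\item[(V1)] $Y^{\le K-1}(\xi,v/d)$.
\item[(V2)] Products of order $\le K$ with one factor $Y^\be((\ell/\rr)\xi)$, in which every factor has order $\le K-1$.
\item[(V3)] Products of order $\le K+1$ with one factor $Y^\be((d/\rr)V)$ or $dL\,Y^\be\xi$, $|\be|\le K-1$, in which every other factor has order $\le K$.
\end{enumerate}
An \emph{inertial remainder} is a sum of terms of the following kinds.
\begin{enumerate}
\item[(I1)] $\tau^{-1}Y^{\le K-1}v$.
\item[(I2)] Products of order $\le K$ with one factor $Y^\be((\ell/\rr)v_t)$, $|\be|\le K-2$.
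\item[(I3)] Products of order $\le K+1$, all factors having order $\le K$, with one derivative of $q$ and one derivative of $(\ell/\rr)\xi$, $(d/\rr)V$ or $v/\rr$. In the last case the derivative of $q$ has order $\le K-1$.
\item[(I4)] $Y^{\le K}(c\,v\otimes\xi)$, restricted to $s\le3s_0$.
\end{enumerate}

\begin{lemm}\label{le:rem}
A viscous remainder has $\|\cdot\|_I\lesssim\tau^\nu\La$. An inertial remainder has $\|\cdot\|_I\lesssim\tau^{\nu-1/2}\La$.
\end{lemm}

\begin{proof}
The terms (V1) and (I1) are covered by Lemma \ref{le:int} (1). In (V2), \eqref{prod} involves only $H^{K-1}$ norms and gives $\tau^\nu(\La/\om)\om+\tau^\nu\La$. In (V3) it gives $\tau^\nu\La+\tau^{-\eta}d^{1/2}\La/\om$, and $d^{1/2}/\om\lesssim\tau^{1/4}$. In (I2) it gives $\tau^{\nu-1/2}\La+\tau^{-3/8-\eta}\La$.

In (I3) and (I4), every term of \eqref{prod} is $\prec\tau^{-1/4}\La$. This follows from the table and from $\om^{1/2}+d^{-1/2}\lesssim\tau^{-1/4}$. In (I4), a differentiated $\ga$ comes with a factor $\ell/\rr$, which we attach to $\xi$.
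\end{proof}

We shall also use
\begin{equation}\label{supt}
\sup_I\|F\|^2\lesssim\tau^{-1}\|F\|_I^2+\|F\|_I\|F_t\|_I .
\end{equation}
It shows that the analogue of $X^2$ with fewer than $K$ derivatives is $O(\tau^\nu\La^2)$ at every time of $I$.

\subsection{Proof of Theorem \ref{th:top}}
Fix $\al$. A \emph{cross term} is a function bounded by $C_K\tau^{-1}|Y^{\al'}v|$, where $C_K$ does not depend on $\mathsf M$. There is none if $j=0$.

\textbf{Step 1: The good unknown.} Write $Y_1=\tilde\lambda\pa_{y_k}$ and let
\[
\mathcal L\ph=\pa_{y_k}(\tilde\lambda\ph)-(V_\ph\cdot\nabla\tilde\lambda+W_\ph\tilde\lambda_s)e_k .
\]
This is the Lie derivative of a flux, and it preserves the divergence condition. A direct computation gives
\begin{equation}\label{lie}
v^0[\mathcal L\ph]=(Y_1+Y^{\le0})v^0[\ph],\qquad\xi^0[\mathcal L\ph]=Y_1\xi^0[\ph]+Y^{\le0}(\xi^0[\ph],v^0[\ph]/d).
\end{equation}
Define
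\[
\zeta=\chi_0Y^\al A,\qquad\Psi=\big(\pa_s(\zeta U),\,-\di(\zeta U)\big),\qquad\Phi=Y_0^i\mathcal L^jw-\Psi .
\]
Then $\Phi$ is divergence free. Up to derivatives of $\ga$ of order $\le K-1$, we have $\zeta=\chi_0\ell^2Y^\al\ga_1$ and $\nabla\zeta=\chi_0\ell Y^\al\ga_2$. The difference $Y^\al\CA-\zeta$ is a smooth static function that vanishes over $\CN$.

We claim that
\begin{equation}\label{gu1}
Y^\al\xi=\xi[\Phi]+P+\text{viscous remainder},\qquad\|P\|\le C_0\tau^{-1/2}X_\al .
\end{equation}
To see this, expand $Y^\al(\xi^0+\bb U)$ by Leibniz's rule and \eqref{lie}. The term $(Y^\al\bb)U$ contains $\nabla^2\zeta\,U/\rr$ and $\nabla\zeta\cdot U/\rr^2$. Exactly these two terms occur in $-\xi^0[\Psi]$, so they cancel in $Y^\al\xi-\xi[\Phi]$. The remaining terms of $\xi^0[\Psi]$ are
\begin{itemize}
\item $\zeta$ times $\rr U_{ss}$, $\nabla U_s$, $\nabla^2U/\rr$, $\nabla U/\rr^2$ or $U_s$;
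\item $\nabla\zeta$ times $U_s$ or $\nabla U/\rr$;
\item terms with derivatives of $\chi_0$, supported where $\rr\approx1$.
\end{itemize}
In addition, $Y^\al U-V_\Phi/J=\zeta U_s/J$ up to terms of lower order. Collecting these terms, we get
\[
|P|\le C_0|Y^\al\ga|(\ell/\rr)|\xi|+C_0|Y^\al\ga_1|\Theta .
\]
By \eqref{sharp}, $\|P\|\le C_0(\|\om^2Y^\al\ga_1\|+\|\om Y^\al\ga_2\|)$. By \eqref{bform}, all other terms are of type (V1), (V2) or (V3), or are $\Theta\,Y^{\le K-1}\ga_1$. The last also has norm $O(\tau^\nu\La)$, and we count it as a viscous remainder. This proves \eqref{gu1}.

Next put $R=Y^\al v-v[\Phi]$. The terms $\nabla\zeta\cdot U/\rr$ cancel, and $R$ is a sum of
\begin{enumerate}[(a)]
\item $Y_0^iY_1^{j'}v$ with $j'<j$, with bounded static coefficients;
\item products of order $\le K$ of derivatives of $\ga$ and one derivative of $(\ell/\rr)V$, every factor having order $\le K-1$;
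\item $(\ell^2/\rr)(Y^{\le K}\ga_1)\,c\,\xi$.
\end{enumerate}
By Lemma \ref{le:int} (1), each of these has $\|\cdot\|_I\lesssim\tau^{\nu+1/2}\La$. For (b) with the high norm on $\ga$, the bound is $\prec\om^{-2}d^{3/2}\La\lesssim\tau^{3/4}\La$. For (c) it is $\prec\ell\om^{-3/2}\La\lesssim\tau^{3/4}\La$.

We now differentiate $R$ in time. The terms (a) give a cross term and (I1).

In (b), if $\pa_t$ falls on $\ga$, we get (I3) by \eqref{bform}. If it falls on $V$, we get (I2), unless $V$ already carries $K-1$ derivatives. In that case we get a cross term, or a term $c_tY^\al V$. The latter is of type (I3), because $c_t=\rr^{-1}Y^{\le1}q$.

The terms (c) give (I3) and $\tau^{-1}\ell\,(Y^{\le K}\ga_1)(\ell/\rr)Y^{\le1}(c\xi)$. The latter has norm $\prec\tau^{-1/4}\La$, and we count it as an inertial remainder. Hence, using \eqref{supt},
\begin{equation}\label{gu2}
R_t=\text{cross term}+\text{inertial remainder},\qquad\sup_I\|R\|\lesssim\tau^\nu\La .
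\end{equation}

It follows that
\begin{equation}\label{test}
\|\xi[\Phi]\|_I+\tau^{-1/2}\|v[\Phi]\|_I\lesssim\La .
\end{equation}
We call a function of time \emph{negligible} if its $L_1(I)$ norm is $O(\tau^\nu\La^2)$. By \eqref{test}, a viscous remainder paired with $\xi[\Phi]$ or $v[\Phi]/d$ is negligible. So is an inertial remainder paired with $v[\Phi]$.

\textbf{Step 2: The differentiated equation.} In \eqref{weak2}, take a time-independent $\ph$ and replace it by $(-\mathcal L)^j\ph$. Apply $Y_0^i$, and integrate by parts in $y$ using \eqref{lie}. Then put $\ph=\Phi(t)$. In the bulk terms, the coefficients of $v^0[\ph]$ and $\xi^0[\ph]$ are acted on by $Y^\al$ plus operators $Y_0^iY_1^{j'}$ with $j'<j$. The surface term becomes exactly $2\int(Y^\al S)W_\Phi$. We treat the three terms in turn.

\textbf{Step 3: The inertial term.} The main part is $\int\bmm\,\pa_tY^\al v\cdot v[\Phi]$. If exactly one derivative is taken off $v_t$, we get a cross term or $c_tY^\al v$, which is of type (I3). If more are taken off, we get (I1) or (I2). The derivatives of $f$ are of type (I3) or (I4), apart from the convection term in $s\ge3s_0$.

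That term is bounded, by H\"older's and Sobolev's inequalities, by
\[
C\sum_{|\be|+|\be'|\le K}\|Y^\be\xi\|\,\|Y^{\be'}\xi\|\,\|v[\Phi]\|^{1/2}\|\xi[\Phi]\|^{1/2}.
\]
Take the factor of lower order in $L_\infty(I)$ by \eqref{supt}, and the other in $L_2(I)$. Interpolate between $\|\xi\|_I\prec\tau^{1/2}$ and \eqref{top}. The product of the two norms is then $\prec\La$. By \eqref{test}, the time integral of the whole term is $\prec\tau^{1/4}\La^2$.

Finally, $|\bmm_t|\le C_0|q|/\ell\le C_0/\tau$ by \eqref{sharp}. With \eqref{gu2}, the inertial term is therefore at least
\[
\frac12\frac d{dt}\int\bmm v[\Phi]\cdot v[\Phi]-\frac{C_0}\tau\|v[\Phi]\|^2-\frac{C_K}\tau\|Y^{\al'}v\|\,\|v[\Phi]\|-\text{negligible}.
\]

\textbf{Step 4: The viscous term.} Before differentiation it is $\int\bc\xi\cdot(\xi^0[\ph]+\bb V_\ph/J)$. The main part after differentiation is $\int\bc\,Y^\al\xi\cdot\xi[\Phi]$. By \eqref{gu1} it equals $2\|Du[\Phi]\|^2$, up to $C_0\tau^{-1/2}X_\al\|\xi[\Phi]\|$ and negligible terms. The term $\int(\bc_\ga Y^\al\ga)\xi\cdot\xi[\Phi]$ satisfies the same bound, by \eqref{sharp}.

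By \eqref{bform}, exactly one term contains $K+1$ derivatives of $\ga$, namely $\int(\ell/\rr)\,c\,(\nabla Y^\al\ga)\,\xi\,V_\Phi$. Integration by parts in $y$ turns it into
\[
-\int(Y^\al\ga)\,\frac\ell\rr\,c\,\xi\,\nabla V_\Phi+\int(Y^\al\ga)\,\frac d\rr\,Y^{\le1}(c\,\xi)\,V_\Phi .
\]
The first integral is again bounded by $C_0\tau^{-1/2}X_\al\|\xi[\Phi]\|$. For the second we use
\[
|(d/\rr)V_\Phi|_2\lesssim dL\,|\xi[\Phi]|_2 ,
\]
which shows that it is a term (V3) paired with $\xi[\Phi]$. The other terms that contain $(d/\rr)V_\Phi$ are handled in the same way. What remains is of type (V1) or (V2).

By Korn's inequality, the viscous term is at least
\[
C_0^{-1}\|\xi[\Phi]\|^2-C_0\tau^{-1}\big(X_\al^2+\|v[\Phi]\|^2\big)-\text{negligible}.
\]

\textbf{Step 5: The surface term.} In this step $s=0$. By Lemma \ref{le:str} (2),
\[
Y^\al S=-\di(\ba\nabla\zeta)+\ell^{-1}(c\,Y^\al\ga+E).
\]
Here $E$ consists of terms of order $\le K$ whose factors have order $\le K-1$, and of $d$ times terms of order $\le K+1$ whose factors have order $\le K$. By \eqref{prod} and $d/\om=\tau^{1/2}$, we have $\|E\|_I\lesssim\tau^\nu\La$. By Lemma \ref{le:str} (3), the pairing of $\ell^{-1}(c\,Y^\al\ga+E)$ with $W_\Phi$ is at most $C_0\tau^{-1/2}X_\al\|\xi[\Phi]\|$ plus a negligible term.

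The kinematic condition gives
\begin{equation}\label{kin}
W_\Phi=\zeta_t+\di(\zeta U)+\ell\,Y^{\le K-1}q .
\end{equation}
Insert this into $2\int\ba\nabla\zeta\cdot\nabla W_\Phi$. The first term gives $\frac d{dt}\int\ba\nabla\zeta\cdot\nabla\zeta$, with an error at most $C_0\tau^{-1}\int\ba\nabla\zeta\cdot\nabla\zeta$ by \eqref{bform}, \eqref{near} and \eqref{sharp}.

In the transport term we integrate $U\cdot\nabla\nabla\zeta$ by parts. Since $|Y^\be U|\prec d^{-1/2}$, this term is
\[
\prec\int d^{-3/2}\big(|\nabla\zeta|^2+|\zeta|^2/d^2\big)\ell^{-1}dy .
\]
As $d^{-3/2}\lesssim\tau^{-3/4}$, its time integral is $\prec\tau^{1/4}\La^2$. The last term of \eqref{kin} contributes at most
\[
C\tau^{1/2}\|\om Y^{\le K}\ga_2\|_I\,\|Y^{\le K}q\|_I\prec\tau^{1/4}\La^2 .
\]

Multiplying \eqref{kin} by $\zeta/(\ell^2\tau)$, we find in the same way
\[
\frac d{dt}\int\frac{\zeta^2}{\ell^2\tau}\le C_0\Big(\frac1\tau\int\frac{\zeta^2}{\ell^2\tau}\Big)^{1/2}\|\xi[\Phi]\|+\text{negligible}.
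\]

\textbf{Step 6: Summation.} Put
\[
\CE_\al=\frac12\int\bmm v[\Phi]\cdot v[\Phi]+\int_M\Big(\ba\nabla\zeta\cdot\nabla\zeta+\frac{\zeta^2}{\ell^2\tau}\Big).
\]
By \eqref{supt} and \eqref{gu2}, each of $\CE_\al$ and $X_\al^2$ is bounded by $C_0$ times the other, plus $C\tau^\nu\La^2$. Steps 3--5 and Young's inequality give
\[
\frac d{dt}\CE_\al+C_0^{-1}\|\xi[\Phi]\|^2\le\frac{C_0}\tau\CE_\al+\frac{C_K}\tau\CE_\al^{1/2}\CE_{\al'}^{1/2}+\text{negligible}.
\]
Multiply by $\mathsf M^i$ and sum over $\al$. The index $\al'$ has one more time derivative than $\al$. So the cross terms add up to at most $C_K\mathsf M^{-1/2}\tau^{-1}\sum\mathsf M^i\CE_\al$, and we choose $\mathsf M\ge C_K^2$. Gronwall's inequality on an interval of length at most $\tau/2$, together with \eqref{gu1}, proves \eqref{step}.

For \eqref{junc}, note that $\tau_n\le\tau_{n-1}$. By \eqref{drift}, $|z_n-z_{n-1}|\lesssim\tau^{7/10}$, so $d_n\le(1+C\ep^{1/5})d_{n-1}$. Thus the new $Y^\al$ equals the old one times a function bounded by $2$, up to operators of lower order. The normalizing factors $\ell$, $\rr$, $\om$, $\tau$ in $X$ change by at most $C_0$. The terms of lower order are controlled by \eqref{supt}. \qed

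\section{Proof of Theorem \ref{th:main} and Theorem \ref{th:stab}}\label{s:6}
\subsection{Proof of Theorem \ref{th:main}}
\textbf{Step 1: Closing the bootstrap.} Let $C_0$ be the constant of Theorem \ref{th:top}. Choose $a\ge2$ with $C_0^2\,(0.8)^{2a}\le1/4$. This is possible because $C_0$ does not depend on $a$ or $K$. Then choose $K$, $\mathsf M$ and $\ep$ in this order.

Suppose that the assumptions of Section \ref{s:3} hold up to $t_n$. For $n\ge1$, \eqref{junc} and \eqref{B3} in the previous step give
\[
C_0X_n(t_n)^2\le\La^2/4+C\tau^\nu\La^2 .
\]
For $n=0$ the liquid is at rest, so $X_0(0)^2\lesssim\ep^{-1}$ and the same bound holds.

Therefore, as long as \eqref{B1}--\eqref{B3} hold in step $n$, \eqref{step} improves the right side of \eqref{B3} to $\La^2/2$. Theorem \ref{th:H1} improves \eqref{B2}, and \eqref{drift} improves \eqref{B1}. Hence none of the three bounds can fail while the solution exists.

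Within a step, $h\ge\tau/4$. By \eqref{top} and \eqref{supt}, $A$ is bounded in $H^5$, and $u$ and $\pa_tu$ are bounded in $H^1$. The stationary Stokes estimate with prescribed stress, together with
\[
\|u\cdot\nabla u\|\le C\|u\|_{H^1}^{3/2}\|u\|_{H^2}^{1/2},
\]
bounds $u$ in $H^2$ and then in $H^3$. The constants here may depend on $\tau$. By Proposition \ref{pr:loc}, the solution exists beyond $t_{n+1}$.

By \eqref{drift},
\[
\tau_{n+1}=\tau_n-\int_{t_n}^{t_{n+1}}(1-b)\,dt+O(\tau_n^{6/5}).
\]
The integral lies between $\tau_n/4$ and $\tau_n/2$. Hence $0.4\le\tau_{n+1}/\tau_n\le0.8$, and the induction continues.

\textbf{Step 2: The limit.} The times $t_n$ increase to a finite $T$, and $m(t)\to0$ as $t\to T$. Integrating \eqref{drift}, we get $\ep/2<T<2\ep$ and
\[
m(t)=(T-t)\big(1+O((T-t)^{1/5})\big)\qquad(t\ge\ep/4).
\]
We also get $z(t)\to z_T$, with $|z(t)-z_T|\lesssim(T-t)^{7/10}$. So $\tau\approx T-t$ and $d^2\approx T-t+(z-z_T)^2$ on $\CN$.

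Assertion (1) follows from \eqref{drift} and Theorem \ref{th:H1}. The sums in Step 3 of the proof of Theorem \ref{th:RP} converge as $n\to\infty$. This gives the convergence in (2). The limit $h_T$ is strictly convex by \eqref{B1}, and its minimum is $0$, attained at $z_T$.

Finally, \eqref{RP} gives
\[
|h(z,t)-h_T(z)-(T-t)|\lesssim d^{3/2}(T-t)^{1/2-\eta}\lesssim d^2(T-t)^{1/5},
\]
which is \eqref{asym}. At $z(t)$ we have $u_r=m'\to-1$ and $\kappa_t=1/m+O(1)$. This proves (3). \qed

\subsection{Proof of Theorem \ref{th:stab}}
The solution of Theorem \ref{th:main} satisfies \eqref{B1}--\eqref{B3} strictly in the step $[t_1,t_2]$, and $t_1=\ep/2>\ep/4$. By Proposition \ref{pr:loc}, the perturbed solution is as close to it as we wish on $[t_1,t_2]$, in any fixed norm. So it satisfies the same assumptions and the same improved bounds there.

Define $\tau_n$, $z_n$, $t_{n+1}$ for $n\ge2$ from the perturbed solution. The estimates of step $n$ use times before $t_{n-1}$ only through the time integrals in Step 3 of the proof of Theorem \ref{th:RP} and in the proof of Theorem \ref{th:H1}. We start these integrals at $t_2$ instead of $0$. Their initial values differ arbitrarily little from those of the unperturbed solution. The induction above then applies for all $n\ge2$, and so does the passage to the limit. \qed

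\appendix
\section{The local theory}
Proposition \ref{pr:loc} is not new, and we indicate its sources. Shibata \cite[Sections 4 and 6]{Sh20} considers uniformly $C^3$ domains in which the weak Dirichlet problem is uniquely solvable. These include bounded domains, exterior domains and perturbed half-spaces. He proves two results for the problem in Hanzawa coordinates.
\begin{itemize}
\item The linearized problem has maximal $L_p$-$L_q$ regularity on finite time intervals.
\item Let $2/p+3/q<1$. Let the initial velocity be compatible and bounded in $B^{2-2/p}_{q,p}$, and let the initial height be sufficiently small in $B_{q,p}^{3-1/p-1/q}$. Then the nonlinear problem has a unique solution in the maximal regularity class, on a time interval determined by the bound.
\end{itemize}
Gravity and $b\Pi$ are smooth boundary terms of lower order. In unbounded domains the contraction is performed with the spatial exponents $q$ and $2$ together, as in \cite{SS24}.

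Choose $1/2<2/p+3/q<1$, so that $H^3\times H^5$ embeds in the space of data. To continue a solution past a time $t^*$, take a smooth reference surface close to the limit surface at $t^*$, and restart shortly before $t^*$.

Smoothness and continuous dependence follow from maximal regularity by the parameter argument of Angenent \cite{An}, used for capillary flows by Pr\"uss and Simonett \cite{PS}. One composes the solution with dilations of time and with flows of tangential vector fields. The implicit function theorem then gives all derivatives in $(t,y)$ after the initial time. The other derivatives follow from the stationary Stokes estimate. For the prepared problem we start at a negative time, so the solution is smooth across $t=0$.

\end{document}
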